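# The fundamental lemma for ramified unitary groups, with weights and parahoric level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a separable quadratic extension of non-archimedean local fields. We prove a fundamental lemma for the Lie algebras of the unitary groups of $E/F$, with no hypothesis on the characteristic or on the ramification, which may be wild. It holds for the stabilizers of arbitrary self-dual lattice chains, and for weighted as well as ordinary orbital integrals. The theorem of Laumon and Ngô is the unramified, hyperspecial, unweighted case in large positive characteristic.

## 0. Introduction

### 0.1. The identity of Laumon and Ngô

Let $\eta$ be the quadratic character of $F^\times$ attached to $E$. Let $P_1,P_2$ be coprime separable monic polynomials with integral coefficients, of degrees $n_1,n_2$ and resultant $R$, whose irreducible factors remain irreducible over $E$.

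The hermitian spaces equipped with a self-adjoint operator of characteristic polynomial $P_\alpha$ fall into finitely many isomorphism classes $c_\alpha$. Write $\epsilon(c_\alpha)$ for the value of $\eta$ on the Gram determinant, and $\mathrm O_{c_\alpha}$ for the number of self-dual lattices stable under the operator. Write $\mathrm O_{c_1,c_2}$ for the same number in the orthogonal sum.

**THEOREM.** *For every $F$ and every $E$,*
$$\sum_{c_1,c_2}\epsilon(c_2)\,\mathrm O_{c_1,c_2}=\eta(R)\,|R|^{-1}\Big(\sum_{c_1}\mathrm O_{c_1}\Big)\Big(\sum_{c_2}\epsilon(c_2)\,\mathrm O_{c_2}\Big).\tag{0}$$

When $E/F$ is unramified, $\eta(R)|R|^{-1}=(-q)^{v(R)}$ and the signs on the right can be dropped. After multiplying the operators by a unit of trace zero, (0) is then Theorem 1.5.1 of Laumon and Ngô [La-Ng], who assume that $F$ has odd characteristic $p>n_1+n_2$.

Our main result, Theorem 1.4.1, extends (0) in two further ways. Self-dual lattices are replaced by self-dual chains of any type, and these are counted with Arthur's weights.

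The earlier results closest to ours are the following.

- Ngô [Ngo] proved the fundamental lemma for all unramified groups in large characteristic. For unramified groups, Hales [Hal] showed how to remove the restriction on $p$ in characteristic zero, and Bartling and Ito [Ba-It] removed it in positive characteristic. Xiao [Xia] and Beuzart-Plessis [Beu] together give a local proof for unramified unitary Lie algebras in characteristic zero.
- Arthur's weighted lemma [Art] is due to Chaudouard and Laumon [Ch-La] for split groups and to Halleck-Dubé [H-D] for unramified groups. Both work at hyperspecial level with $p$ large.
- At parahoric level, Kazhdan and Varshavsky [Ka-Va] transfer Deligne–Lusztig functions. They work without weights, in characteristic zero, and under a restriction on $p$.

For wildly ramified unitary groups in characteristic zero, transfers are known to exist, but we know of no earlier explicit identity in arbitrary rank. Nor do we know of a weighted lemma for ramified unitary groups or at general parahoric level.

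### 0.2. The method

Add an integral scalar to the second operator. The two sums on the right of (0) do not change. If the residue field is large, a suitable scalar makes $R$ a unit, and then (0) is easy. So the task is to show that the left side, divided by $\eta(R)|R|^{-1}$, is invariant under this translation.

After a Fourier transform, this invariance says that certain orbital integrals vanish unless a partial trace is integral. When $E/F$ is at most tamely ramified, that follows from the support of the test function. In the wild case the support is too large, and the vanishing comes from a cancellation: the Fourier transform is unchanged when the hermitian form $h$ is replaced by $h((1+sY)\cdot,\cdot)$, where $Y$ is the dual variable and $s$ lies in the conductor of $\eta$.

A weighted integral is not invariant under translation. It is, up to a universal factor, a sum of terms each invariant under one partial translation, and this is enough.

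Several ideas are borrowed. That compatibility with the Fourier transform can force a fundamental lemma was observed in [Ka-Va] and [Beu]. Reading endoscopic integrals in the germs of Jacquet–Rallis integrals is Xiao's idea [Xia]. Counting semistable points in place of weighted points comes from [Ch-La]. The passage to positive characteristic uses close local fields, as in [Ba-It], and the enlargement of the residue field is the device used in [Ngo].

### 0.3. Plan

Chapter 1 states the theorem. Chapter 2 replaces the weight by the condition that a lattice contain a given vector. Chapter 3 proves the invariance under translations in characteristic zero, and Chapter 4 concludes. Chapter 5 deduces the version for skew-adjoint operators in the tamely ramified case.

### 0.4. Scope of the results

The one deep input of the main theorem is W. Zhang's theorem on Jacquet–Rallis transfer, recalled in 3.1.

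We treat Lie algebras only. Every regular semisimple element is allowed, with the weight attached to the Levi subgroup in which it is elliptic. If $E/F$ is ramified and $n_2$ is odd, both sides of (0) vanish, as one sees by scaling the forms by a unit which is not a norm. In odd rank one therefore takes $n_2$ even.

The self-adjoint and skew-adjoint counts are equivalent when the exponent of the different is even, and Chapter 5 treats exponent $1$. We do not treat the skew-adjoint count in the remaining case, where $F$ is $2$-adic and $E$ is generated by the square root of a uniformizer.

## 1. Weighted orbital integrals and lattice chains

### 1.1. The data

Let $O,\varpi,q,v$ be the ring of integers, a uniformizer, the residue cardinality and the valuation of $F$. Extend $v$ and $|\cdot|=q^{-v}$ to an algebraic closure. Let $\pi$ be a uniformizer of $E$, and $\pi^dO_E$ the different. The conductor of $\eta$ is $\varpi^dO$.

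Fix a finite family $(A_i)_{i\in\Sigma}$ of finite separable extensions of $F$, with integral generators $X_i$ whose minimal polynomials $P_i$ are distinct. For $S\subset\Sigma$, write $A_S$, $X_S$, $P_S$ for the products. For disjoint $S,S'$ put
$$D_S=|\operatorname{disc}P_S|^{1/2},\qquad R(S,S')=\operatorname{Nm}_{A_{S'}/F}P_S(X_{S'}).$$
Then $D_{S\cup S'}=D_SD_{S'}|R(S,S')|$. Each $a\in A_S^\times$ defines a hermitian form $h_a(x,y)=\operatorname{Tr}(ax\bar y)$ on $A_S\otimes E$. We write $\epsilon(a)$ for the value of $\eta$ on its Gram determinant. It equals $\eta(\operatorname{Nm}a)\,\epsilon(1)$.

Let $I$ be the set of indices for which $A_i\otimes E$ is a field, and fix a partition $I=I_1\sqcup I_2$. For $j\in J=\Sigma-I$, write $A_j\otimes E=V_j^+\oplus V_j^-$. Both summands are isotropic copies of $A_j$. Let $k_j$ be their residue degree over $E$. Since $P_j$ is a norm from $E[T]$, every resultant $R(\{j\},S)$ is a norm from $E$.

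For $S\subset J$ and $c\in A_I^\times$, let $V_c(S)$ be the space $A_{I\cup S}\otimes E$ with the form $h_{(c,1)}$. Sums over $c$ will run through integral representatives of $A_I^\times$ modulo norms from $A_I\otimes E$.

### 1.2. Self-dual chains

Fix an integer $e\ge1$. A *chain* in an $E$-vector space is a decreasing sequence of lattices $L=(L_r)_{r\in\mathbb Z}$ with $L_{r+e}=\pi L_r$. Repetitions are allowed. Its *type* is $(\dim L_r/L_{r+1})_{r\bmod e}$. To keep track of types, fix arbitrary complex numbers $z_r$ and put
$$z^L=\prod_{r\bmod e}z_r^{\dim L_r/L_{r+1}}.$$
In a hermitian space, the dual chain is $L^\#_r=\{x: h(x,L_{1-r})\subset\pi O_E\}$. For $e=1$, a self-dual chain is a self-dual lattice $L_0$. As $e$ varies one obtains all hereditary orders stable under adjunction.

Put $\mathfrak A_k=\{g:gL_r\subset L_{r+k}\text{ for all }r\}$. We use the following standard facts. Every subspace has a complement such that $L$ is the sum of its intersections with the two. Moreover $\operatorname{tr}\mathfrak A_1\subset\pi O_E$, and the dual of $\mathfrak A_0$ for the trace form is $\pi^{-1}\mathfrak A_1$.

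Let $\mathcal X_c(S)$ be the set of self-dual chains of $X$-stable lattices in $V_c(S)$. Let $\Lambda_S$ be the group generated by the elements $(\varpi_j,\varpi_j^{-1})$ acting on $V_j^+\oplus V_j^-$, for $j\in S$, where $\varpi_j$ is a uniformizer of $A_j$. Put $\delta=v(\operatorname{disc}P_\Sigma)$.

**LEMMA 1.2.1.** (i) *The set $\mathcal X_c(S)$ is a finite union of free $\Lambda_S$-orbits.*

(ii) *Suppose that $c$ is integral and $2\ell>\delta$. Let $\iota$ be a primitive idempotent of $A_{I\cup S}\otimes E$. For every $L\in\mathcal X_c(S)$, at least one of $\varpi^\ell\iota$ and $\varpi^\ell\bar\iota$ lies in $L_0$.*

*Proof.* Let $\widetilde O$ be the maximal order. We have $\varpi^\delta\widetilde O\subset O_E[X]$. Hence there are finitely many $X$-stable chains up to multiplication by powers of the uniformizers of the field factors. Self-duality bounds the exponents at $i\in I$ and the sum of the two exponents at $j\in S$. This gives (i).

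If $\varpi^\ell\iota\notin L_0$, there is $y\in L_1$ with $h(\varpi^\ell\iota,y)\notin\pi O_E$. Then $\varpi^\ell\bar\iota y\notin\varpi\widetilde O$, so $\varpi^{1-\ell}\bar\iota\in\widetilde Oy$. Thus $\varpi^{\delta+1-\ell}\bar\iota\in L_0$, which gives (ii). ∎

### 1.3. Weights

A *signed subset* $B$ of $S$ is a subset $|B|$ together with a sign for each of its elements. It defines an isotropic subspace $W_B=\bigoplus V_j^{\pm}$ and a linear form $\xi(B)=\sum\pm\xi_j$ on $\mathbb R^S$.

Choose a reference chain in each $V_j^+$, and take its dual in $V_j^-$. Let $L^\circ$ denote any direct sum of these. For a chain $N$ in a sum of spaces $V_j^\pm$, put
$$\deg N=\frac1e\sum_{r\bmod e}[N_r:L^\circ_r],$$
where the bracket is the relative $O_E$-length. For $L\in\mathcal X_c(S)$, define the polytope
$$\Pi(L)=\{\xi\in\mathbb R^S:\ \xi(B)\ge\deg(L\cap W_B)\text{ for all }B\}.$$
The generators of $\Lambda_S$ translate it by $\pm k_j$ along the coordinate axes. Its volume does not depend on the reference chains. For $E/F$ unramified and $e=1$, this volume is Arthur's weight for the Levi subgroup $\prod_{j\in S}\mathrm{GL}(V_j^+)\times\mathrm U(V_c(\emptyset))$.

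### 1.4. Statement of the theorem

In the ring $\mathbb C[x_j:j\in J]/(x_j^2)$, with $x^S=\prod_{j\in S}x_j$, put
$$\mathcal J(I_1,I_2)=\eta(R(I_1,I_2))\sum_{S\subset J}x^S\,D_{I\cup S}\sum_c\epsilon(c_{I_2})\sum_{L\in\Lambda_S\backslash\mathcal X_c(S)}z^L\operatorname{vol}\Pi(L).$$
Its coefficients are weighted $\kappa$-orbital integrals: $\eta(R(I_1,I_2))\epsilon(c_{I_2})$ is, up to normalization, the Langlands–Shelstad factor without its absolute value ([Wal 3], [Xia, §3]). Writing $\emptyset$ in place of $I_1$ or $I_2$ means that those indices are deleted from the data, while $J$ is kept.

**THEOREM 1.4.1.** *For every non-archimedean local field $F$, every separable quadratic extension $E$, and all data as above,*
$$\mathcal J(I_1,I_2)\,\mathcal J(\emptyset,\emptyset)=\mathcal J(I_1,\emptyset)\,\mathcal J(\emptyset,I_2).$$

For $J=\emptyset$, $e=1$ and $z_0=1$, this is (0). The sums run over both hermitian spaces of the given dimension. Exchanging $I_1$ and $I_2$ gives a second identity, and the two together determine the contribution of each space.

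To obtain Arthur's form of the identity, note that $\mathcal J(\emptyset,\emptyset)$ has constant term $1$. Put
$$\mathcal S=\mathcal J(\emptyset,\emptyset)^{1/2},\qquad \mathcal S^+(I_1)=\mathcal J(I_1,\emptyset)/\mathcal S,\qquad \mathcal S^-(I_2)=\mathcal J(\emptyset,I_2)/\mathcal S.$$
Written out, these relations are the recursion of [Art] that defines stable weighted integrals, with his coefficients $1/2$ absorbed in $\mathcal S$. The theorem says that $\mathcal J(I_1,I_2)=\mathcal S^+(I_1)\mathcal S^-(I_2)$. The coefficient of $x^J$ on the right is the sum over the endoscopic groups obtained by distributing the blocks $j\in J$ between the two unitary factors.

### 1.5. Two examples

Let $E/F$ be ramified and $P_2=(T-b)(T-b')$, with $m=v(b-b')$. Represent the forms on the two eigenlines by units $c,c'$. A stable self-dual lattice is obtained by gluing along $O_E/\varpi^k$, where $0\le k\le m$, by a unit $u$ satisfying $c+c'u\bar u\equiv0\bmod\varpi^k$. The terms with $k<d$ cancel in the signed sum, and
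$$\sum_{c_2}\epsilon(c_2)\,\mathrm O_{c_2}=4\eta(-1)\,(q^d+q^{d+1}+\dots+q^m).$$
So (0) is not vacuous in the wild case, and its terms depend on the conductor.

The theorem does not extend to arbitrary hermitian lattices. Let $E/F$ be unramified, $P_1=T-b$ and $P_2=T-b'$. Count the stable lattices contained in their dual with quotient $O_E/\varpi^2$. The signed count is $2$ if $m=0$, and $2+(q^2-q-2)$ if $m=1$. After division by $(-q)^m$ these become $2$ and $1-q$, whereas any sum of products of lattice counts on the two lines is independent of $m$.

## 2. Truncation by a vector

### 2.1. Counting extensions

For $L\in\mathcal X_c(S)$ and a signed subset $B$, let $L/B$ be the image of $L\cap W_B^\perp$ in $W_B^\perp/W_B$. It belongs to $\mathcal X_c(S')$, where $S'=S-|B|$.

**LEMMA 2.1.1.** *Let $N$ be an $X$-stable chain in $W_B$, and let $L'\in\mathcal X_c(S')$. The number of $L\in\mathcal X_c(S)$ with $L\cap W_B=N$ and $L/B=L'$ is*
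$$|R(|B|,I\cup S')|^{-1}\,\alpha(N),$$
*where $\alpha(N)$ depends only on $N$ and $X_{|B|}$. Each such $L$ has $z^L=z^Nz^{N^\#}z^{L'}$.*

*Proof.* Write $V_c(S)=W\oplus V'\oplus W^*$, with $W=W_B$. The possible chains $L\cap W^\perp$ are the $(1+y)(N\oplus L')$, where $y$ runs through $\operatorname{Hom}(V',W)/\operatorname{Hom}(L',N)$. Stability means that $Xy-yX\in\operatorname{Hom}(L',N)$. This leaves $|R(|B|,I\cup S')|^{-1}$ choices.

Fix one. Since $\operatorname{Tr}_{E/F}$ is surjective, $1+y$ extends to an element of the unipotent radical of the stabilizer of $W$ in the unitary group. After conjugating by it, we have $L\cap W^\perp=N\oplus L'$. The operator $X$ has become block triangular, with the same diagonal blocks. Its block $V'\to W$ respects the chains, and hence so does the adjoint block $W^*\to V'$. Call its corner block $\beta$, so that $\beta=\beta^*$.

As $L'$ is self-dual, it splits off. Thus $L=L'\oplus(1+w)(N\oplus N^\#)$, with $w\in\operatorname{Hom}(W^*,W)$ taken modulo $\mathfrak a=\operatorname{Hom}(N^\#,N)$. Self-duality means $w+w^*\in\mathfrak a$. Stability means $\beta+Xw-wX\in\mathfrak a$, which is then equivalent to $\beta+Xw+w^*X\in\mathfrak a$.

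The map $w\mapsto(w+w^*,\,Xw+w^*X)$ is injective, because the spectra of $X$ on $W$ and $W^*$ are disjoint. By dimension it is a bijection onto the pairs of self-adjoint maps $W^*\to W$. The set of solutions is therefore a translate of the set for $\beta=0$. We let $\alpha(N)$ be its cardinality modulo $\mathfrak a$. ∎

### 2.2. Semistable chains

Fix $\xi\in\mathbb R^J$. Call $L\in\mathcal X_c(S)$ *semistable* if $\xi_S\in\Pi(L)$. Call a chain $N$ in $W_B$ *positive* if
$$\deg N-\deg(N\cap W_{B'})>\xi(B)-\xi(B')\quad\text{for all }B'\subsetneq B.$$

**LEMMA 2.2.1.** *For each $L$ there is exactly one $B$ such that $L\cap W_B$ is positive and $L/B$ is semistable.*

*Proof.* Consider all sets $C$ of summands chosen among the $V_j^\pm$ and, if it is nonzero, $V_c(\emptyset)$. On this last summand take a self-dual reference chain, and let it contribute $0$ to $\xi(C)$. Write $W_C$ for the corresponding sum, and put $\mu(C)=\deg(L\cap W_C)-\xi(C)$. Then
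$$\mu(C)+\mu(C')\le\mu(C\cap C')+\mu(C\cup C'),\qquad \mu(C^\perp)=\mu(C).$$
The sets maximizing $\mu$ are thus stable under intersection and under $\perp$. The smallest one, $B_0$, satisfies $B_0\subset B_0^\perp$, so it is a signed subset. It has the two required properties.

Let $B$ have them too. The inequality gives $\mu(B\cap B_0)\ge\mu(B)$, so $B\subset B_0$ by positivity. Semistability then gives $\mu(B_0)\le\mu(B)$, so $B=B_0$. ∎

### 2.3. Removing the weight

Fix $\ell$ with $2\ell>\delta$, and let $u=\varpi^\ell\cdot1\in V_c(S)$. Put
$$W(S,c)=\sum_{L\in\mathcal X_c(S),\ u\in L_0}z^L.$$
The sum is finite, since $L_0$ lies between $O_E[X]u$ and its dual. By Lemma 1.2.1, the component of $u$ in $V_c(\emptyset)$ always lies in $L_0$. So $W(S,c)$ depends only on the class of the integral element $c$. Set
$$\mathcal N(I_1,I_2)=\eta(R(I_1,I_2))\sum_{S\subset J}\prod_{j\in S}(-k_jx_j)\;D_{I\cup S}\sum_c\epsilon(c_{I_2})\,W(S,c).$$

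**PROPOSITION 2.3.1.** *We have $\mathcal N(I_1,I_2)=\mathcal C\,\mathcal J(I_1,I_2)$, where $\mathcal C$ has constant term $1$ and is independent of $I_1$ and $I_2$.*

*Proof.* Let $u_B$ be the component of $u$ in $W_B$. We first claim that
$$(-1)^{\#S}\,\mathbf 1[u\in L_0]=\sum_B(-1)^{\#B}\,\mathbf 1[u_B\in L_0].$$
For each $j$, Lemma 1.2.1 provides a sign for which the component of $u$ lies in $L_0$. The terms containing $j$ with that sign cancel the terms not containing $j$. The one remaining term is the left side.

Now apply Lemma 2.2.1 to $L/B$ in each term. The right side becomes
$$\sum_B\vartheta(L\cap W_B)\,\mathbf 1[L/B\text{ semistable}],$$
where, for a chain $N$ in $W_B$,
$$\vartheta(N)=\sum_{B'\subset B}(-1)^{\#B'}\,\mathbf 1[u_{B'}\in N_0]\ \mathbf 1[N/(N\cap W_{B'})\text{ positive}].$$

The function $\vartheta$ has finite support on $X$-stable chains, uniformly for bounded $\xi$. To see this, write $N=\prod\varpi_j^{-\lambda_j}N^1$, with $N^1$ in a finite set. If some $\lambda_j$ is very negative, every term vanishes: the first condition fails when $j\in B'$, and the second fails when $j\notin B'$. If all the $\lambda$'s are bounded below and some $\lambda_j$ is very large, the terms $B'$ and $B'\cup\{j\}$ cancel.

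The semistable chains are also finite in number. We may therefore sum over $L$ using Lemma 2.1.1, and obtain
$$(-1)^{\#S}D_{I\cup S}W(S,c)=\sum_B C_\xi(B)\;D_{I\cup S'}\sum_{L'\in\mathcal X_c(S')\text{ semistable}}z^{L'},$$
where $S'=S-|B|$ and $C_\xi(B)=D_{|B|}\sum_N\alpha(N)z^Nz^{N^\#}\vartheta(N)$.

Integrate over $\xi_S\in\prod_{j\in S}[0,k_j)$. The two factors in each term involve disjoint sets of variables. The last sum integrates to $\sum z^{L'}\operatorname{vol}\Pi(L')$, taken over $\Lambda_{S'}\backslash\mathcal X_c(S')$. This proves the proposition, with $\mathcal C=\sum_Bx^{|B|}\int C_\xi(B)\,d\xi_{|B|}$. ∎

Theorem 1.4.1 is thus equivalent to the vanishing of
$$\mathcal E=\mathcal N(I_1,I_2)\mathcal N(\emptyset,\emptyset)-\mathcal N(I_1,\emptyset)\mathcal N(\emptyset,I_2)$$
for one value of $\ell$ with $2\ell>\delta$, and then it gives the vanishing for all such values.

## 3. Invariance under translations

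In this chapter $F$ has characteristic zero.

### 3.1. Jacquet–Rallis transfer

Let $V$ run through the two hermitian spaces of dimension $n$, and let $\mathfrak h(V)$ be the space of self-adjoint operators. Consider test functions
$$\phi=(\phi_V),\quad \phi_V\in C_c^\infty(\mathfrak h(V)\times V),\qquad \phi'\in C_c^\infty(\mathfrak{gl}_n(F)\times F^n\times (F^n)^*).$$

Let $A=F[X]$ be étale of degree $n$, and $a\in A^\times$. Identify $(A\otimes E,h_a)$ with one of the spaces $V$, and $A$ with $F^n$ by any basis. Put $a^*=\operatorname{Tr}(a\,\cdot)$ and $\omega(X)=\eta\det(1,X,\dots,X^{n-1})$. Define
$$W_\phi(X,a)=\int_{\mathrm U(V)}\phi_V(g^{-1}Xg,\,g^{-1}1)\,dg,$$
$$W_{\phi'}(X,a)=\omega(X)\int_{\mathrm{GL}_n(F)}\phi'(g^{-1}Xg,\,g^{-1}1,\,a^*g)\,\eta(\det g)\,dg.$$
We say that $\phi$ and $\phi'$ *match* if these agree for all $(X,a)$. This is the usual notion, since these orbits are dense among the relatively regular ones, on which the integrals are locally constant.

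Let $\psi$ be an additive character of conductor $O$. Let $\mathcal F$ be the Fourier transform in the first variable, for the kernel $\psi(\operatorname{tr}XY)$ and the self-dual measure.

**THEOREM 3.1.1** (W. Zhang). (i) *Every $\phi$ matches some $\phi'$.*

(ii) *There are constants $\nu_V\ne0$ such that $\phi$ matches $\phi'$ if and only if $(\nu_V\mathcal F\phi_V)$ matches $\mathcal F\phi'$.*

See [Zha, §§3–4], in particular Theorem 4.17, and [Xia, §2] for this formulation. The constants are computed in [Cha, §3.4]. There is no restriction on $p$ or on $E/F$.

There are finitely many $\mathrm U(V)$-orbits of self-dual chains. Indeed, the forms for which a given chain is self-dual make up a compact set, on which $\mathfrak A_0^\times$ has open orbits. Put $\mathfrak h(L)=\mathfrak h(V)\cap\mathfrak A_0$. From now on we take
$$\phi_V=\sum_{L\bmod\mathrm U(V)}\frac{z^L}{\operatorname{vol}(\operatorname{Stab}L)}\ \mathbf 1_{\mathfrak h(L)}\otimes\mathbf 1_{L_0},$$
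so that $W(S,c)=W_\phi(X_{I\cup S},\,\varpi^{2\ell}(c,1))$.

### 3.2. A symmetry of the Fourier transform

Call an operator $Y$ *small* if $\pi^{d+1}Y$ is topologically nilpotent. Let $\Omega$ be the set of small operators with trace in $O$. It is defined by an open and closed condition on the characteristic polynomial. Let $\mathsf S$ be a set of representatives of $\varpi^dO/\varpi^{2d}O$, with $\mathsf S=\{0\}$ if $d=0$.

**LEMMA 3.2.1.** *Let $Y$ be small, with characteristic polynomial in $F[T]$. Then $sY$ is topologically nilpotent for $s\in\mathsf S$, and*
$$\prod_{s\in\mathsf S}\frac{1+\eta\det(1+sY)}2=\mathbf 1[\operatorname{tr}Y\in O].$$

*Proof.* If $d\le1$, the eigenvalues have valuation $>-1$, so the trace is integral. This settles $d=0$.

If $d\ge1$, the eigenvalues of $sY$ have valuation $>(d-1)/2$. Their elementary symmetric functions of degree at least $2$ therefore lie in $\varpi^dO$, and
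$$\det(1+sY)\equiv1+s\operatorname{tr}Y\pmod{\varpi^d}.$$
This class depends only on $s$ modulo $\varpi^{2d}$. It is always $1$ if the trace is integral. Otherwise $d\ge2$ and it takes every value in $1+\varpi^{d-1}O$, a group on which $\eta$ is not trivial. ∎

**LEMMA 3.2.2.** *The functions $\mathcal F\phi_V$ are supported in $\Omega\times V$. For regular semisimple $Y\in\Omega$ and $s\in\mathsf S$,*
$$W_{\mathcal F\phi}(Y,a(1+sY))=W_{\mathcal F\phi}(Y,a).$$

*Proof.* Let $\mathfrak h(L)^\vee$ be the dual of $\mathfrak h(L)$ for the trace form, and let $Y\in\mathfrak h(L)^\vee$. Since $1\in\mathfrak h(L)$, we have $\operatorname{tr}Y\in O$. For $g\in\mathfrak A_0$ we have $g+g^*\in\mathfrak h(L)$, so $\operatorname{Tr}_{E/F}\operatorname{tr}(Yg)\in O$. Hence
$$Y\in\pi^{-d-1}\mathfrak A_1.\tag{1}$$
This proves the assertion on supports.

For the second assertion we may assume $d\ge1$. Now $W_{\mathcal F\phi}(Y,a)$ is the sum of $z^L[\mathfrak h(L)^\vee:\mathfrak h(L)]^{-1/2}$ over the chains $L$ which are self-dual for $h_a$ and satisfy $1\in L_0$ and $Y\in\mathfrak h(L)^\vee$.

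Put $y=1+sY$, and mark by a prime the objects attached to $h_{ay}$. Let $L$ occur in either of the two sums. By (1), $y\in\mathfrak A_0^\times$, so $L$ is self-dual for both forms. Moreover
$$\mathfrak h'(L)=\mathfrak h(L)y=y^{-1}\mathfrak h(L),\qquad \mathfrak h'(L)^\vee=y^{-1}\mathfrak h(L)^\vee.$$
The two indices are therefore equal. Also, $Y\in\mathfrak h'(L)^\vee$ means that $Y+sY^2\in\mathfrak h(L)^\vee$.

By (1), $sY^2\in\pi^{-2}\mathfrak A_1$. So for $g\in\mathfrak h(L)$ we have $\operatorname{tr}(sY^2g)\in\pi^{-1}O_E\cap F=O$. Thus $sY^2\in\mathfrak h(L)^\vee$, and the two sums have the same terms. ∎

For a function $\Psi(Y,w,w^*)$ supported where $Y$ is small, put
$$\tau_s\Psi(Y,w,w^*)=\Psi(Y,w,w^*(1+sY)),\qquad \mathsf T=\prod_{s\in\mathsf S}\frac{1+\tau_s}2.$$

**COROLLARY 3.2.3.** *The function $\phi$ matches a function $\phi'$ such that $\mathcal F\phi'=\mathsf T\Psi_0$, with $\Psi_0$ supported where $Y\in\Omega$.*

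*Proof.* Take any $\phi_0'$ matching $\phi$, and put $\Psi_0=\mathbf 1_\Omega\,\mathcal F\phi'_0$. By Lemma 3.2.2, $\Psi_0$ matches $(\nu_V\mathcal F\phi_V)$.

We have $W_{\tau_s\Psi}(Y,a)=W_\Psi(Y,a(1+sY))$. On $\Omega$, Lemma 3.2.1 gives $\eta\det(1+sY)=1$, so this substitution does not change $V$. By Lemma 3.2.2, $\mathsf T\Psi_0$ matches $(\nu_V\mathcal F\phi_V)$ as well. Now apply Theorem 3.1.1(ii). ∎

We fix such a $\phi'$ in each dimension.

**LEMMA 3.2.4.** *Let $Z$ be a distribution on $\mathfrak{gl}_m(F)\times(F^m)^*$ which transforms under $\mathrm{GL}_m(F)$ by an unramified twist of $\eta\circ\det$. If $\Psi$ is supported where $Y$ is small, then $Z(\mathsf T\Psi)=Z(\mathbf 1[\operatorname{tr}Y\in O]\,\Psi)$.*

*Proof.* By Lemma 3.2.1 it suffices to show that $Z(\tau_s\Psi)=Z(\eta\det(1+sY)\,\Psi)$.

Each topologically nilpotent operator lies in a maximal order. After a finite partition of the support, we may thus assume that $sY$ stays in one maximal order $\mathfrak M$. Refining further, we may take $\Psi=\mathbf 1_U\otimes\Phi$, where $U=Y_0+\varpi^M\mathfrak M$ is so small that $\Phi(w^*(1+sY))$ and $\eta\det(1+sY)$ do not depend on $Y\in U$.

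The element $g=1+sY_0\in\mathfrak M^\times$ normalizes $U$. So $\tau_s\Psi$ is the translate of $\Psi$ by $g$. Since $\det g$ is a unit, the assertion follows. ∎

### 3.3. Germs at $a=0$

Fix $S\subset J$. Put $A=A_{I\cup S}$ and $X=X_{I\cup S}$, and use a basis of $A$ made of bases of the $A_i$. Let $W(a;t)$ be the integral $W_{\phi'}(X,a)$ with $\eta(\det g)$ replaced by $\chi_t(\det g)$, where $\chi_t=\eta\,t^{v}$. It is a Laurent polynomial in $t$.

**PROPOSITION 3.3.1.** *If all components of $a$ are small enough, then*
$$D_{I\cup S}\,W(a;t)=\sum_{S_+\sqcup S_-=I\cup S}\eta(R(S_+,S_-))\ \chi_t(\operatorname{Nm}a_{S_-})^{-1}\ \Xi_{S_+,S_-}(X;t).$$
*Here $\Xi_{S_+,S_-}$ is rational in $t$, with a pole of order at most $\#\Sigma$ at $t=1$. It is unchanged when an element $b\in O$ is added to $X_{S_-}$, provided that $X$ remains regular.*

*Proof.* The set of $g$ for which $g^{-1}Xg$ lies in a given compact set is compact modulo $A^\times$. Choose $\beta\in C_c^\infty(\mathrm{GL}_n(F))$ with $\int_{A^\times}\beta(xg)\,d^\times x=1$ on the relevant such set. Put
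$$\Phi(x,y)=\int\beta(g)\,\phi'(g^{-1}Xg,\,g^{-1}x,\,y^*g)\,\chi_t(\det g)\,dg.$$
This lies in $C_c^\infty(A\times A)[t^{\pm1}]$, and
$$W(a;t)=\omega(X)\int_{A^\times}\Phi(x^{-1},ax)\,\chi_t(\operatorname{Nm}x)\,d^\times x.$$

Suppose first that $A$ is a field. When $xy$ is small we have $\Phi(x,y)=\Phi(x,0)+\Phi(0,y)-\Phi(0,0)$. Summing geometric series, the last integral equals, for small $a$,
$$\int\Phi(x^{-1},0)\chi_t(\operatorname{Nm}x)\,d^\times x+\chi_t(\operatorname{Nm}a)^{-1}\int\Phi(0,x)\chi_t(\operatorname{Nm}x)\,d^\times x.$$
These Tate integrals are taken by rational continuation, and their poles are simple. In general, writing $\Phi$ as a sum of tensors gives
$$W(a;t)=\omega(X)\sum_{S_+,S_-}\chi_t(\operatorname{Nm}a_{S_-})^{-1}Z_{S_+,S_-}(t),$$
where $Z_{S_+,S_-}$ is the Tate integral of the restriction of $\Phi$ to $A_{S_+}\times A_{S_-}$.

Fix the partition. Let $Q$ be the parabolic subgroup stabilizing $A_{S_+}$, with nilpotent radical $\mathfrak n$. For an Iwasawa decomposition $g=(m_+,m_-)nk$, put
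$$\chi(g)=\eta(\det g)\,t_+^{v(\det m_+)}\,t_-^{v(\det m_-)}.$$
The integral
$$\int\phi'(g^{-1}Xg,\ g^{-1}1_{S_+},\ 1_{S_-}^*g)\,\chi(g)\,dg\tag{2}$$
converges for $|t_-|<1<|t_+|$. By the same reduction to Tate integrals it is rational, and its value at $t_+=t_-=t$ is $Z_{S_+,S_-}(t)$.

For block diagonal $Y$, a vector $w\in A_{S_+}$ and a linear form $w^*$ on $A_{S_-}$, put
$$\phi'^Q(Y,w,w^*)=\int_{\mathrm{GL}_n(O)}\int_{\mathfrak n}\phi'(k^{-1}(Y+y)k,\ k^{-1}w,\ w^*k)\,\eta(\det k)\,dy\,dk.$$
The unipotent radical fixes $w$ and $w^*$, and the map $n\mapsto n^{-1}Xn-X$ has Jacobian $|R(S_+,S_-)|$. So (2) equals $|R(S_+,S_-)|^{-1}Z_X(\phi'^Q)$, where
$$Z_X(\Psi)=\int\Psi(m^{-1}Xm,\ m^{-1}1_{S_+},\ 1_{S_-}^*m)\,\chi(m)\,dm$$
is an integral over the Levi subgroup.

We have $\det(1,X,\dots,X^{n-1})=\pm R(S_+,S_-)$ times the corresponding determinants for $X_{S_+}$ and $X_{S_-}$, with a sign independent of $X$. This gives the stated expansion, where $\Xi_{S_+,S_-}$ is the value at $t_+=t_-=t$ of
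$$\pm D_{S_+}D_{S_-}\,\omega(X_{S_+})\,\omega(X_{S_-})\,Z_X(\phi'^Q).$$

Only the last factor could change when $b$ is added to $X_{S_-}$. The map $\phi'\mapsto\phi'^Q$ commutes with $\mathcal F$. It takes $\tau_s$ to the same operator in the variables $(Y_-,w^*)$, since $w^*(Y+y)=w^*Y_-$. After the translation, the last factor is therefore
$$(Z_X\circ\mathcal F^{-1})\big(\psi(-b\operatorname{tr}Y_-)\ \mathsf T\Psi_0^Q\big).$$
In the domain of convergence, $Z_X\circ\mathcal F^{-1}$ is equivariant as in Lemma 3.2.4. That lemma replaces $\mathsf T$ by $\mathbf 1[\operatorname{tr}Y_-\in O]$. The result does not depend on $b\in O$. ∎

### 3.4. The endoscopic part of the germ

**PROPOSITION 3.4.1.** *Let $\mathcal Y$ be a finite set of regular elements of $X_\Sigma+O^\Sigma$, and let $\ell$ be large. As a function on $\mathcal Y$, the coefficient of $x^S$ in $\mathcal N(I_1,I_2)$ is a sum $\sum_{K\subset S}F_K$ with the following property. The function $F_K$ takes the same value at two points whose components in $I\cup S$ differ by an element of $O\cdot1_{I_2\cup K}$.*

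*Proof.* For $i\in I$, choose an integral $\theta_i\in A_i^\times$ with $\eta(\operatorname{Nm}\theta_i)=-1$. Let $\sigma_i$ be the substitution $a_i\mapsto\theta_ia_i$. Apply
$$\prod_{i\in I_1}\Big(\frac{1+\sigma_i}2\Big)^{\#\Sigma+1}\ \prod_{i\in I_2}\frac{1-\sigma_i}2$$
to the expansion of Proposition 3.3.1 at $a=\varpi^{2\ell}$, and take the constant term at $t=1$.

Since $W(S,c)$ depends only on the class of $c$, the left side gives
$$2^{-\#I}D_{I\cup S}\sum_c\eta(\operatorname{Nm}c_{I_2})\,W(S,c).$$

On the right, $\sigma_i$ acts by $1$ if $i\in S_+$, and by $-t^{-v(\operatorname{Nm}\theta_i)}$ if $i\in S_-$. The terms with $I_2\not\subset S_-$ are killed. The terms with $I_1\not\subset S_+$ acquire a zero of higher order than their pole.

What remains are the terms $S_-=I_2\cup K$, for $K\subset S$. For these, $\eta(R(S_+,S_-))=\eta(R(I_1,I_2))$, because resultants involving $J$ are norms. Multiply through by this sign. Each term is then the constant term of $\Xi_{S_+,S_-}$ times a function of $t$ independent of $X$. Proposition 3.3.1 gives its invariance. ∎

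## 4. End of the proof

### 4.1. The case of a unit resultant

**LEMMA 4.1.1.** *Theorem 1.4.1 holds if $\Sigma=\Sigma'\sqcup\Sigma''$, with $I_1\subset\Sigma'$, $I_2\subset\Sigma''$ and $R(\Sigma',\Sigma'')\in O^\times$.*

*Proof.* The idempotents of the decomposition lie in $O[X]$. So every chain decomposes, and its polytope is a product. With the evident notation,
$$\mathcal J(I_1,I_2)=\eta(R(I_1,I_2))\,\mathcal J'(I_1,\emptyset)\,\mathcal J''(\emptyset,I_2).$$
The other three series factor in the same way, without the sign.

It remains to see that the sign is $1$ unless $\mathcal J''(\emptyset,I_2)=0$. The element $y=P_{I_1}(X_{\Sigma''})$ is a unit of $O[X_{\Sigma''}]$. Hence the $X$-stable self-dual chains are the same for $h_a$ and for $h_{ay}$. The components $y_j$, for $j\in J$, are absorbed by multiplying $V_j^+$ by $y_j$, which preserves degrees. The substitution $c\mapsto cy_{I_2}$ thus leaves the weighted counts unchanged, and it multiplies $\epsilon(c)$ by $\eta(R(I_1,I_2))$. ∎

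### 4.2. Characteristic zero and large residue field

Put $n=\deg P_\Sigma$.

**PROPOSITION 4.2.1.** *Theorem 1.4.1 holds if $F$ has characteristic zero and $q>n^2\,3^{2^{\#J}}$.*

*Proof.* It suffices to treat the coefficient $\mathcal E_J$ of $x^J$ in $\mathcal E$, since the others correspond to smaller sets $J$.

Choose elements $b_K\in O$, one for each $K\subset J$, with the following property. No nontrivial combination of them with coefficients in $\{0,\pm1\}$ is congruent, modulo the maximal ideal, to a difference of two roots of $P_\Sigma$, equal or not. The bound on $q$ allows us to choose them one after another. For a family $\mathcal U$ of subsets of $J$, put
$$X^{\mathcal U}=X_\Sigma+\sum_{K\in\mathcal U}b_K\,1_{I_2\cup K}.$$
Two components either receive the same translations or acquire a unit resultant. So $X^{\mathcal U}$ is regular. Take $\ell$ large enough for all these elements.

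Apply Proposition 3.4.1 to the four series occurring in $\mathcal E$, and multiply out. We find that $\mathcal E_J(X^{\mathcal U})=\sum_KG_K(\mathcal U)$, where $G_K(\mathcal U)$ does not depend on whether $K$ belongs to $\mathcal U$. Therefore
$$\sum_{\mathcal U}(-1)^{\#\mathcal U}\,\mathcal E_J(X^{\mathcal U})=0.$$
If $\mathcal U$ is not empty, Lemma 4.1.1 applies to $X^{\mathcal U}$ with $\Sigma''=I_2\cup\bigcap_{K\in\mathcal U}K$, and that term vanishes. Hence $\mathcal E_J(X_\Sigma)=0$. ∎

### 4.3. Changing the field

Let the data now be arbitrary. Fix $\ell$ with $2\ell>\delta$, and take as representatives $c$ the elements with components $1$ or $\theta_i$. The identity $\mathcal E=0$ involves finitely many values of $\eta$, finitely many valuations, and the numbers of chains of each type that occur in the $W(S,c)$. We first express these numbers by congruences.

Let $m=\dim V_c(S)$ and $a=\varpi^{2\ell}(c,1)$. Use the basis $1,X,\dots,X^{m-1}$, and let $H$ be the Gram matrix of $h_a$. We count the $X$-stable chains which are self-dual for $h_a$ and have $1\in L_0$. They satisfy $O_E^m\subset L_0\subset H^{-1}O_E^m$.

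Fix a type. Let $L^1$ be a chain of that type split by the basis, with $L^1_0=O_E^m$, and let $\mathfrak A$ be its order. Each chain to be counted has the form $\varpi^{-v(\det H)-1}gL^1$, with $g\in\mathfrak A$ unique modulo $\mathfrak A^\times$. The valuation of $\det g$ is prescribed by $H$ and the type.

Given that valuation, the remaining conditions are
$$h_a(L_r,L_{1-r})\subset\pi O_E,\qquad g^{-1}Xg\in\mathfrak A,\qquad 1\in L_0.$$
By Cramer's rule they are polynomial congruences in the coordinates of $g$ over $O$. For $M$ large in terms of $m$ and $v(\det H)$, the number of chains is therefore
$$\frac{\#\{g\in\mathfrak A/\varpi^M\mathfrak A\text{ satisfying these conditions}\}}{\#(\mathfrak A/\varpi^M\mathfrak A)^\times\cdot|\det g|^{2m}}.\tag{3}$$

*Small residue fields.* Let $F$ have characteristic zero. Let $F_f$ be its unramified extension of degree $f$, where $f\equiv1\bmod 2\cdot n!$. Extension of scalars to $F_f$ preserves the sets $I$ and $J$, the valuations, the $k_j$, and the values of $\eta$ on $F^\times$.

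By Greenberg's construction [Gre], the numerator of (3) over $F_f$ counts the $\mathbb F_{q^f}$-points of a fixed constructible set. The denominator is a nonvanishing polynomial in $q^f$. Clear the denominators in a coefficient of $\mathcal E$. By the rationality of zeta functions [Dwo], the result is a finite sum $\sum\lambda_\nu\alpha_\nu^{f}$, with $\alpha_\nu\neq0$.

By Proposition 4.2.1, this sum vanishes for all large $f$ in our arithmetic progression. By a Vandermonde argument it vanishes at $f=1$. This proves the theorem in characteristic zero.

*Positive characteristic.* Let $F$ have characteristic $p$, and take $M$ large. Choose a local field $F^\flat$ of characteristic zero whose ring of integers, modulo the $M$-th power of a uniformizer, is isomorphic to $O/\varpi^M$.

Each of the rings $O_E$ and $O_{A_i}$ has the form $O[T]/(Q)$, with $Q$ monic. Lift these polynomials from $O/\varpi^M$ to $O_{F^\flat}$. The resulting rings are again discrete valuation rings, since this can be read modulo $\varpi^2$. Lift the $X_i$ and the $\theta_i$ as well.

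Traces, norms, resultants and discriminants then agree modulo $\varpi^M$. In particular $d$ and $\delta$ are preserved. So are the finitely many values of $\eta$ that we use, since $\eta$ is determined by the norm of $\pi$ and the norms of units modulo $\varpi^d$. The partition into $I$ and $J$ is preserved too, because $i\in I$ exactly when $\eta\circ\operatorname{Nm}_{A_i/F}$ is nontrivial.

Finally, the numbers (3) agree. So $\mathcal E$ is the same over $F$ and over $F^\flat$, where it vanishes. This completes the proof of Theorem 1.4.1. ∎

## 5. Skew-adjoint operators in the tame case

Let $E/F$ be tamely ramified, with $\bar\pi=-\pi$, and let $J=\emptyset$. Let $\mathrm O'_c$ be the number of self-dual lattices stable under the skew-adjoint operator $\gamma=X/\pi$. In odd dimension these are the orbital integrals of a special maximal parahoric subalgebra. Suppose that $n_2=\deg P_{I_2}$ is even, and put $n_1=\deg P_{I_1}$ and $R'=\pi^{-n_1n_2}R(I_1,I_2)\in F^\times$.

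**THEOREM 5.1.** *We have*
$$\sum_{c_1,c_2}\epsilon(c_1)^{n_1-1}\epsilon(c_2)^{n_1}\,\mathrm O'_{c_1,c_2}=\eta(R')\,|R'|^{-1}\Big(\sum_{c_1}\epsilon(c_1)^{n_1-1}\mathrm O'_{c_1}\Big)\Big(\sum_{c_2}\mathrm O'_{c_2}\Big).$$

*Proof.* The condition $XL_0\subset\pi L_0$ adds one congruence to (3). By the last step of 4.3, we may therefore assume that $F$ has characteristic zero.

Put $f_V=\sum_L\operatorname{vol}(\operatorname{Stab}L)^{-1}\mathbf 1_{\mathfrak h(L)}$, with $e=1$. Identity (0) extends to non-elliptic elements when lattices are counted modulo $\Lambda_S$. Indeed, Lemma 2.1.1, applied to one split factor at a time, multiplies its two normalized sides by the same numbers. Thus the family $(f_V)$ has the family $(f_{V_1}\otimes\epsilon(V_2)f_{V_2})$ as an endoscopic transfer, orbital integrals being summed over the hermitian spaces on each side.

In characteristic zero, transfer to an endoscopic group, including the quasi-split inner form, commutes with the Fourier transforms once each is multiplied by the Weil index of its invariant form ([Wal 1], [Wal 2], [Ngo]; see [Xia] for a local proof for unitary groups). In an orthogonal basis of $V$, one sees that the Weil index of the trace form on $\mathfrak h(V)$ is $\epsilon(V)^{\dim V-1}$ times a constant depending only on the dimension.

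By (1), and since $\pi^{-1}O_E\cap F=O$, we have $\mathfrak h(L)^\vee=\mathfrak h(V)\cap\pi^{-1}\mathfrak A_0$. Its index over $\mathfrak h(L)$ depends only on the dimension. Applying the Fourier transform therefore gives the stated formula for all regular semisimple $\gamma$, up to a constant depending only on $n_1$ and $n_2$.

To find the constant, take $\gamma_2$ with only split factors and unit eigenvalues. Take $\gamma_1$ topologically nilpotent, with only split factors apart from one line if $n_1$ is odd. All lattices then decompose, and the sums on the right are nonzero. Moreover $R'$ is a unit congruent to $\det(\gamma_2)^{n_1}$, and
$$\eta(\det\gamma_2)=\eta(-1)^{n_2/2}=\epsilon(c_2).$$
So the constant is $1$. ∎

## Bibliography

[Art] J. Arthur, A stable trace formula I, *J. Inst. Math. Jussieu* **1** (2002), 175–277.

[Ba-It] S. Bartling, K. Ito, Close fields, affine Springer fibers and fundamental lemmas, arXiv:2603.18574.

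[Beu] R. Beuzart-Plessis, A new proof of the Jacquet–Rallis fundamental lemma, *Duke Math. J.* **170** (2021), 2805–2814.

[Cha] P.-H. Chaudouard, On relative trace formulae: the case of Jacquet–Rallis, *Acta Math. Vietnam.* **44** (2019), 391–430.

[Ch-La] P.-H. Chaudouard, G. Laumon, Le lemme fondamental pondéré I, *Compos. Math.* **146** (2010), 1416–1506; II, *Ann. of Math.* **176** (2012), 1647–1781.

[Dwo] B. Dwork, On the rationality of the zeta function of an algebraic variety, *Amer. J. Math.* **82** (1960), 631–648.

[Gre] M. Greenberg, Schemata over local rings, *Ann. of Math.* **73** (1961), 624–648.

[Hal] T. Hales, On the fundamental lemma for standard endoscopy: reduction to unit elements, *Canad. J. Math.* **47** (1995), 974–994.

[H-D] C. Halleck-Dubé, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

[Ka-Va] D. Kazhdan, Y. Varshavsky, On endoscopic transfer of Deligne–Lusztig functions, *Duke Math. J.* **161** (2012), 675–732.

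[La-Ng] G. Laumon, B. C. Ngô, Le lemme fondamental pour les groupes unitaires, *Ann. of Math.* **168** (2008), 477–573.

[Ngo] B. C. Ngô, Le lemme fondamental pour les algèbres de Lie, *Publ. Math. IHÉS* **111** (2010), 1–169.

[Wal 1] J.-L. Waldspurger, Le lemme fondamental implique le transfert, *Compositio Math.* **105** (1997), 153–236.

[Wal 2] J.-L. Waldspurger, Transformation de Fourier et endoscopie, *J. Lie Theory* **10** (2000), 195–206.

[Wal 3] J.-L. Waldspurger, Les facteurs de transfert pour les groupes classiques : un formulaire, *Manuscripta Math.* **133** (2010), 41–82.

[Xia] J. Xiao, Endoscopic transfer for unitary Lie algebras, arXiv:1802.07624.

[Zha] W. Zhang, Fourier transform and the global Gan–Gross–Prasad conjecture for unitary groups, *Ann. of Math.* **180** (2014), 971–1049.
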